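\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\bi}{{\bar\imath}}
\newcommand{\Ent}{\mathcal S}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title{\Large Phase Separation in Lennard--Jones Mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two species of classical particles in $\mathbb R^3$ which interact
through untruncated 12--6 Lennard--Jones potentials, combined by the
Lorentz--Berthelot rules. We prove that if the ratio of the diameters is large and
the two repulsive coefficients are comparable, then the mixture has a first order
demixing transition. For one fixed mixture this holds at every temperature and at
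every pressure above an explicit threshold. The species are not related by a
symmetry, and the coexisting phases may be arbitrarily dense or cold. The proof
needs no information on the structure of these phases: an entropy inequality,
applied to the Gibbs state at a lowered chemical potential, takes the place of the
usual cluster expansions. To our knowledge this is the first proof of a phase
transition for a three dimensional system with 12--6 interactions. The
one--component problem remains open.
\end{abstract}

\section{Introduction}

The subject of this paper is the coexistence of phases for classical particles in
$\mathbb R^3$ with the 12--6 interaction of Lennard--Jones. This is the standard
model of simple matter, and its phase diagrams are known in detail from
simulation. It is a long--standing problem to derive a phase transition for such a
potential from the Gibbs distribution (see \cite{Si}, \cite{LMP}, \cite{HJLP}). As
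far as we know, this has not been done for any number of components. Here we do it
for two. The potentials are not truncated and no hard core is added. The
interaction between unlike particles is the one dictated by the customary
combining rules.

Most of what is known about continuum mixtures concerns the model of Widom and
Rowlinson \cite{WR} and its relatives. Ruelle \cite{R71} proved demixing in the
symmetric hard core case, Lebowitz and Lieb \cite{LL} allowed a soft repulsion,
and a geometric proof was found in \cite{CCK}. Two lines of work are closest to
ours. Georgii and H\"aggstr\"om \cite{GH} admit a superstable background
potential, but it has to be the same for all pairs of species, and the additional
repulsion between unlike particles has finite range. Bricmont, Kuroda and Lebowitz
\cite{BKL}, and later Mazel, Suhov and Stuhl \cite{MSS}, dispense with symmetry by
means of Pirogov--Sinai theory; their models have hard core interactions and pure
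phases which are close to ideal gases. Neither approach covers Lennard--Jones
potentials.

For a single species, transitions have been established in one dimension with
slowly decaying attraction \cite{J}, for Kac potentials with a four--body term
\cite{LMP}, for a pair potential adapted to a fixed grid \cite{HJLP} and for
saturated many--body interactions \cite{DR}. Very recently, radial pair potentials
in $\mathbb R^3$ with a transition were constructed in \cite{O1} and \cite{O2}.
They are designed for the purpose, and the decay obtained is $O(|x|^{-3-1/32})$.

The limits of our result should be stated at the outset. It does not give the
liquid--vapor or the freezing transition of the one--component Lennard--Jones
system. The required ratio of diameters is finite but far beyond that of real
atoms, and we have not tried to optimize it. On the other hand, there is no
restriction on the temperature and no upper bound on the density.

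\subsection{Motivation}

Let species $i\in\{1,2\}$ have diameter $\sigma_i$ and well depth
$\varepsilon_i$. Particles of types $i$ and $j$ at distance $t$ interact through
\begin{equation}\label{LJ}
4\varepsilon_{ij}\left[\Big(\frac{\sigma_{ij}}{t}\Big)^{12}
-\Big(\frac{\sigma_{ij}}{t}\Big)^{6}\right],\qquad
\sigma_{ij}=\frac{\sigma_i+\sigma_j}{2},\qquad
\varepsilon_{ij}=\sqrt{\varepsilon_i\varepsilon_j}.
\end{equation}
The last two formulas are the Lorentz--Berthelot rules. Asymmetric Lennard--Jones
mixtures are seen to separate in simulations, even in the supercritical region;
see e.g., \cite{SH}.

The discussion in the rest of this subsection is informal. Diameters are combined
by an arithmetic mean and energies by a geometric mean. So if
$\sigma_2\gg\sigma_1$ while
$\varepsilon_2\sigma_2^{12}\approx\varepsilon_1\sigma_1^{12}$, the coefficient $A$
of $t^{-12}$ for unlike particles is much larger than all other coefficients. At
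unit pressure, a gap of width $D$ between the two pure substances costs about
$D+AD^{-8}$ per unit area. The surface tension is therefore of order $A^{1/9}$. By
contrast, two unrelated samples of the \emph{same} substance can be joined at a
cost of order one per unit area. This is so whether that substance is a gas, a
liquid or a crystal.

In the absence of symmetry, one would like to exploit the large surface tension
through the theory of Pirogov and Sinai \cite{PS}, \cite{Z}. That theory needs the
partition function of each phase, in a region of \emph{arbitrary shape}, with an
error which is small compared with the cost of the boundary. Such estimates
usually come from a cluster expansion, and none is available for dense
Lennard--Jones matter. We obtain the necessary upper bound from Shearer's
inequality \cite{CGFS}, \cite{MT}. (For other uses of this inequality in the study
of ordered phases see \cite{K}, \cite{PeS}.) We then show that a homogeneous state
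cannot contain a substantial amount of both species. Coexistence follows by a
connectedness argument, in the manner of \cite{KS}.

\subsection{The Grand Canonical Setting}

We work with the potentials
$$
\varphi_{ij}(t)=a_{ij}t^{-12}-b_{ij}t^{-6},\qquad A:=a_{12}=a_{21},\qquad
b_{12}=b_{21},
$$
at inverse temperature $\beta$. We assume, for some $K\ge1$, that
\begin{equation}\label{HK}
K^{-1}\le a_{11},a_{22}\le K,\qquad 0\le b_{ij}\le K,\qquad \beta\ge K^{-1}.
\end{equation}
For an integer $L$, let $\mathbb T_L=\mathbb R^3/L\mathbb Z^3$, with volume
$V=L^3$ and quotient distance $|x-x'|$. A configuration $\omega$ consists of $N_1$
points of type 1 and $N_2$ points of type 2. We write $d\omega$ for the sum over
$N_1,N_2$ of Lebesgue measure divided by $N_1!N_2!$. This measure factorizes over
disjoint regions and over types. For $\mu=(\mu_1,\mu_2)\in\mathbb R^2$ put
$$
H_\mu(\omega)=\sum_{\{x,x'\}\subset\omega}\varphi_{i(x)i(x')}(|x-x'|)
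-\mu_1N_1-\mu_2N_2,\qquad
\Xi_L(\mu)=\int e^{-\beta H_\mu}\,d\omega ,
$$
where $i(x)$ is the type of $x$. The Gibbs measure is
$\nu_{L,\mu}=\Xi_L(\mu)^{-1}e^{-\beta H_\mu}d\omega$, and the pressure is
$$
p(\mu)=\lim_{L\to\infty}p_L(\mu),\qquad p_L(\mu)=\frac{1}{\beta V}\log\Xi_L(\mu).
$$
The limit exists and is the same for free boundary conditions (Lemma \ref{LIM}).
The function $p$ is nonnegative, convex and nondecreasing in each variable.

The points $\rho=(\rho_1,\rho_2)$ of the subdifferential $\partial p(\mu)$ are the
equilibrium densities at $\mu$. A \emph{first order transition} occurs at $\mu$ if
there is more than one of them. The canonical free energy, which is the Legendre
transform of $p$, is then affine on the segment that joins any two.

\subsection{Statements of Main Theorems}

We write $\bi=3-i$ for the type opposite to $i$, and we set Boltzmann's constant
equal to one.

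\begin{thm}[Main Theorem]\label{MAIN}
For every $\delta\in(0,1)$ there are $s_0$ and $C$ with the following property.
Consider the mixture \eqref{LJ} in $\mathbb R^3$, with
$$
s:=\frac{\sigma_2}{\sigma_1}\ge s_0,\qquad
\delta\le\frac{\varepsilon_2\sigma_2^{12}}{\varepsilon_1\sigma_1^{12}}
\le\frac1\delta .
$$
Then for every temperature $T>0$ and every
$$
P\ \ge\ \delta\,\frac{\varepsilon_1}{\sigma_1^3}\,
\max\big\{1,(T/\varepsilon_1)^{5/4}\big\}
$$
there are chemical potentials at which the pressure equals $P$ and is not
differentiable. At these chemical potentials there are two nonzero equilibrium
densities $\rho^{(1)}$ and $\rho^{(2)}$ with
$$
\frac{\rho^{(i)}_{\bi}}{\rho^{(i)}_1+\rho^{(i)}_2}\le Cs^{-12/25}<\frac12,
\qquad i=1,2 .
$$
\end{thm}

This will be obtained by scaling from the next statement, which also covers
mixtures that do not obey the combining rules.

\begin{thm}\label{RED}
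For every $K$ there are $A_0$ and $c>0$ such that the following holds under
\eqref{HK} whenever $A\ge A_0$.

(A) If $p(\mu)=1$, then $\partial p(\mu)$ contains a point $\rho$ with
$\min(\rho_1,\rho_2)\le 2A^{-2/25}$.

(B) There is a $\mu^*$ with $p(\mu^*)=1$ such that $\partial p(\mu^*)$ contains
two points $\rho^{(1)},\rho^{(2)}$ with
$$
\rho^{(i)}_i\ge c>2A^{-2/25}\ge\rho^{(i)}_{\bi},\qquad i=1,2.
$$
\end{thm}

Since $\delta$ is arbitrary, any prescribed temperature and positive pressure can
be accommodated in Theorem \ref{MAIN}. In particular, species 1 may be in any part
of its own phase diagram.

\section{Scales \& Contours}\label{SC}

From now on, $c$ and $C$ denote positive constants which depend only on $K$, and
$A$ is large depending only on $K$. As $\beta\ge1/K$, any quantity bounded by $C$
is also bounded by $C\beta$. The limit $L\to\infty$ is taken last. With
$\psi(t)=C(1+t)^{-6}$, the potentials satisfy
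\begin{equation}\label{POT}
\frac{t^{-12}}{2K}+\frac A4\,\ind_{\{i\ne j\}}\,t^{-12}-\psi(t)
\ \le\ \varphi_{ij}(t)\ \le\ a_{ij}t^{-12}.
\end{equation}
Place one particle of type $i$ anywhere in each of the unit cubes of a sublattice
of spacing two. The pair energy is at most $C$ per particle, so
$p(\mu)\ge(\mu_i-C)/8$. Hence there is a $C_0=C_0(K)>0$ such that
\begin{equation}\label{MU}
p(\mu)=1\quad\Longrightarrow\quad\mu_1,\mu_2\le C_0 .
\end{equation}
Until the end of Section \ref{CS}, we fix $\mu$ with $p(\mu)=1$.

Let $m$ be the integer part of $A^{1/100}$, so that
$m^{100}\le A\le 2m^{100}$, and set
$$
r=m^{10},\qquad \ell=m^{12},\qquad \eta=m^{-8}\le 2A^{-2/25}.
$$
We take $L$ to be a multiple of $\ell$. The torus is divided into \emph{cells} $u$
of side $1$, \emph{boxes} $q$ of side $r$ and \emph{blocks} $y$ of side $\ell$;
each block consists of $m^6$ boxes. Every bad block will cost at least
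$cr^3=cm^{30}$, and all errors will be at most $Cm^{29}$ per block.

The set of blocks is a discrete torus $\Lambda$, on which $|y-z|$ denotes the
sup--norm distance. Blocks at distance one are \emph{adjacent}, and connectedness
always refers to this relation. For $R\subset\Lambda$, let $|R|$ be the number of
its blocks and let $\partial R$ be the set of those adjacent to
$\Lambda\setminus R$.

Let $n_u$ and $N_y$ count the particles of both types in a cell and in a block. A
cell is \emph{overfull} if $n_u>m$. Particles in overfull cells are
\emph{irregular}, and all others are \emph{regular}. Put
$$
X_y=\sum_{u\subset y,\ n_u>m}n_u^5,\qquad X(R)=\sum_{y\in R}X_y .
$$
A configuration is \emph{tame at} the block $z$ if
$$
X_y<m^{30}(1+|y-z|)^3\qquad\text{for all }y\in\Lambda .
$$
This property survives the deletion of particles. It implies that $z$ has at most
$X_z/m^4\le m^{26}$ irregular particles. Write $\bar N_y=\max(N_y,m\ell^3)$. By
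H\"older's inequality,
\begin{equation}\label{GROW}
\bar N_y\le m\ell^3\big[1+(X_y/\ell^3)^{1/5}\big],
\quad\text{so}\quad
\bar N_y\le 2m\ell^3(1+|y-z|)^{3/5}\ \text{ if tame at }z .
\end{equation}

\begin{definition}
Let $\theta=\theta(K)>0$ be the constant chosen in Lemma \ref{BOX}, and let
$n_i(q)$ be the number of regular particles of type $i$ in the box $q$. The box is
\emph{thin} if $n_1(q),n_2(q)<\theta r^3$. It is \emph{$i$--pure} if
$n_i(q)\ge\theta r^3$ and $n_{\bi}(q)\le m^{21}$. Otherwise it is \emph{mixed}.
A box is \emph{faulty} if it is thin, or mixed, or if it is $i$--pure and touches
a box which is $\bi$--pure.

A block $z$ is \emph{good} if it contains no faulty box and the configuration is
tame at $z$. Otherwise it is \emph{bad}. The connected components of the set of
bad blocks are the \emph{contours}.
\end{definition}

All boxes of a good block are $i$--pure with the same $i$, which we call the type
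of the block. Adjacent good blocks have the same type. Moreover,
\begin{equation}\label{MINO}
\text{a good block of type $i$ has at most $2m^{27}=2\eta\ell^3/m$ particles of
type $\bi$.}
\end{equation}

For a given $y$, the blocks $z$ with $m^{30}(1+|y-z|)^3\le X_y$ are all bad. They
form a (possibly empty) ball around $y$ with at most $8m^{-30}X_y$ elements. So if
$\Gamma$ is a union of contours which contains $F$ faulty boxes, then
\begin{equation}\label{SIZE}
m^{30}|\Gamma|\le m^{30}F+8X(\Gamma).
\end{equation}

The tails of the potentials will be handled by two sums. In the first, $|u-v|$ is
the distance between the centers of the cells.

\begin{lemma}\label{SUMS}
(i) If $B$ is a union of cells whose surface has area $a$, then
$$
\sum_{u\subset B,\ v\not\subset B}(1+|u-v|)^{-6}\le Ca .
$$
(ii) Let the configuration be tame at every block of $\partial R$. Call a pair of
distinct blocks $(y,y')$ \emph{crossing} if $y\in R$, and either $y'\notin R$ or
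one of $y,y'$ lies in $\partial R$. Then
$$
\sum_{\mathrm{crossing}}\bar N_y\bar N_{y'}|y-y'|^{-6}\le Cm^2\ell^6|\partial R| .
$$
\end{lemma}

\begin{proof}
For each displacement $w$ fix a shortest lattice path, and use its translates to
join all pairs with that displacement. In (i), take paths which pass through faces
of cells. The path from $u$ to $v$ crosses the surface of $B$, and a given unit
face is crossed by at most $C|w|$ translates. It remains to note that
$\sum_w|w|(1+|w|)^{-6}<\infty$.

In (ii), the path of adjacent blocks from $y$ to $y'$ contains some
$z\in\partial R$. By \eqref{GROW},
$\bar N_y\bar N_{y'}\le4m^2\ell^6(1+|w|)^{6/5}$. A given $z$ lies on at most
$1+|w|$ translates, and $\sum_w(1+|w|)^{11/5-6}<\infty$.
\end{proof}

We cannot estimate all contours separately, since the small ones contribute to the
exact pressure of each phase. We therefore cut the system only along the large
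ones.

\begin{definition}
A \emph{cut} is a partition $(\Gamma,R_1,R_2)$ of $\Lambda$ in which no block of
$R_1$ is adjacent to a block of $R_2$. The parts may be empty. A configuration is
\emph{compatible} with the cut if

(C1) $\Gamma$ is a union of contours;

(C2) every block of $\partial R_i$ is good and of type $i$;

(C3) $R_i$ contains at most $\eta\ell^3|R_i|$ particles of type $\bi$.
\end{definition}

Note that $|\partial R_1|+|\partial R_2|\le26|\Gamma|$. With the constant $C_1$
from Lemma \ref{STAB}, define the event
$$
\mathcal E=\Big\{N_1\ge\eta V,\quad N_2\ge\eta V,\quad
\sum_un_u^2\le C_1V\Big\}.
$$

\begin{lemma}\label{CUT}
Let $J\ge2$ and $L\ge10J\ell$. For every $\omega\in\mathcal E$ there are an
integer $j\in[1,J]$ and a compatible cut such that every component of $\Gamma$ has
at least $j$ blocks, and
$$
j=J\qquad\text{or}\qquad|\Gamma|\ge e^{-mj}|\Lambda| .
$$
\end{lemma}

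\begin{proof}
Suppose that there are at least $e^{-m}|\Lambda|$ bad blocks. Then take $j=1$, let
$\Gamma$ be the set of all bad blocks and let $R_i$ be the set of good blocks of
type $i$. Condition (C3) follows from \eqref{MINO}. So we may assume that there
are fewer than $e^{-m}|\Lambda|$ bad blocks.

The \emph{width} of a contour is one plus its diameter; it is at most the number
of its blocks. Let $j$ be the smallest integer below $J$ for which there are at
least $e^{-mj}|\Lambda|$ contours of width $j$, and let $j=J$ if there is none.
Let $\Gamma$ be the union of the contours of width at least $j$. The assertions on
the size of $\Gamma$ and of its components are then clear.

Each remaining contour $\gamma$ can be lifted to $\mathbb Z^3$. Its \emph{hull}
$\hat\gamma$ is the union of $\gamma$ with the bounded components of its
complement. Its \emph{rim} consists of the blocks outside $\hat\gamma$ which are
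adjacent to $\hat\gamma$. These are adjacent to $\gamma$ and therefore good. By
Lemma \ref{RIM}, they all have the same type.

Any other contour which meets $\hat\gamma$ lies in a bounded component of the
complement of $\gamma$, and so has smaller width. Consequently $\Gamma$ meets no
hull and no rim, and two hulls are either nested or else disjoint and not
adjacent. Let $U$ be the union of the hulls. Let $R_i$ consist of the good blocks
of type $i$ outside $U$, together with the maximal hulls whose rim has type $i$.
This defines a cut which satisfies (C1) and (C2).

It remains to verify (C3). By the choice of $j$,
$$
|U|\le\sum_{n\ge1}n^3e^{-mn}|\Lambda|\le2e^{-m}|\Lambda| .
$$
On $\mathcal E$, the Cauchy--Schwarz inequality shows that $U$ and the bad blocks
together contain at most $Ce^{-m/2}V$ particles. By \eqref{MINO}, the good blocks
of type $\bi$ contain at most $2\eta V/m$ particles of type $i$. So at least
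$\eta V/2$ particles lie in good blocks of type $i$ outside $U$. By \eqref{GROW}
each such block has at most $2m\ell^3$ particles, whence
$|R_i|\ge m^{-9}|\Lambda|/4$. The number of particles of type $\bi$ in $R_i$ is
therefore at most
$$
\frac2m\,\eta\ell^3|R_i|+Ce^{-m/2}V\le\eta\ell^3|R_i| . \qedhere
$$
\end{proof}

\section{The Comparison State}\label{CS}

In this section we bound the weight of a cut. The contribution of $\Gamma$ is
controlled by energy estimates, which are carried out in Appendix A. The regions
$R_i$ are another matter. They can be arbitrarily large and irregular, so no error
proportional to their volume is permitted.

\subsection{Definition and Entropy}

\begin{definition}\label{COMP}
For $h\ge0$, let $\mu^{i,h}$ be obtained from $\mu$ by lowering $\mu_{\bi}$ by
$h$. We call $\nu_{L,\mu^{i,h}}$ a \emph{comparison state for type $i$} if it
gives $N_{\bi}$ an expectation of at most $2\eta V$. In that case we put
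$$
\pi_i=p_L(\mu^{i,h})+\eta h .
$$
\end{definition}

A comparison state is invariant under all translations of $\mathbb T_L$. Apart
from this and the small density of one species, we shall use only the moment
bounds of Lemma \ref{STAB}, which hold uniformly in $h$.

An \emph{atom} is a pair consisting of a cell and a type. For a set $\mathcal A$
of atoms, let $f_{\mathcal A}$ be the density, with respect to $d\omega$, of the
restriction of the comparison state to $\mathcal A$. Its entropy is
$\Ent(\mathcal A)=-\E\log f_{\mathcal A}$. A set of blocks is identified with the
set of all its atoms. We use the following standard facts.

The entropy is subadditive, and an atom with mean occupation $\rho$ has entropy at
most $\rho(1-\log\rho)$, the value for a Poisson process. For the whole torus,
with $\mu'=\mu^{i,h}$,
\begin{equation}\label{GIBBS}
\Ent(\Lambda)-\beta\,\E H_{\mu'}=\log\Xi_L(\mu').
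\end{equation}
In particular all these entropies are finite. Finally, for every
$Q\subset\Lambda$,
\begin{equation}\label{SHEAR}
\Ent(Q)\ge\frac{|Q|}{|\Lambda|}\,\Ent(\Lambda).
\end{equation}
This is Shearer's inequality for the translates of $Q$. Indeed, order $\Lambda$
and let $s_y$ be the conditional entropy of $y$ given all earlier blocks. Since
conditioning lowers entropy, the chain rule gives
$\Ent(Q)=\Ent(Q+t)\ge\sum_{y\in Q+t}s_y$ for each $t\in\Lambda$. Averaging over
$t$ yields \eqref{SHEAR}.

\subsection{Pasting}

For $R\subset\Lambda$, let $\mathcal K_i(R)$ be the set of configurations in $R$
which are tame at every block of $\partial R$, have no particle of type $\bi$ in
$\partial R$, and have at most $\eta\ell^3|R|$ such particles in all.

\begin{prop}\label{PASTE}
Given a comparison state for type $i$, we have for every $R\subset\Lambda$
$$
\log\int_{\mathcal K_i(R)}e^{-\beta H_\mu(\xi)}\,d\xi
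\ \le\ \beta\pi_i\ell^3|R|+C\beta m^{29}|\partial R| .
$$
\end{prop}

\begin{proof}
Take $i=1$, and write $\mu'=\mu^{1,h}$ and $H'=H_{\mu'}$. On $\mathcal K_1(R)$ we
have $H_\mu=H'-hN_2\ge H'-\eta h\ell^3|R|$. So it is enough to prove that
\begin{equation}\label{GOAL}
\log\int_{\mathcal K_1(R)}e^{-\beta H'}d\xi
\le\frac{|R|}{|\Lambda|}\log\Xi_L(\mu')+C\beta m^{29}|\partial R| .
\end{equation}
We do this by filling $Q=\Lambda\setminus R$ with a sample of the comparison
state.

Let $\mathcal D$ consist of the atoms of type 2 in $\partial Q$ and the atoms of
type 1 in the cells of $Q$ which touch $R$. There are at most
$C\ell^3|\partial R|$ of the former and $C\ell^2|\partial R|$ of the latter. Let
$\omega$ be distributed according to the comparison state and let $\xi'$ be its
restriction to $Q\setminus\mathcal D$. Write $W(\xi,\xi')$ for the interaction
energy between two configurations. We restrict the integral $\Xi_L(\mu')$ to
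configurations which lie in $\mathcal K_1(R)$ on $R$ and are empty on
$\mathcal D$. Jensen's inequality, applied to the integral over
$Q\setminus\mathcal D$, gives
\begin{equation}\label{JEN}
\Xi_L(\mu')\ge\int_{\mathcal K_1(R)}e^{-\beta H'(\xi)}
\exp\Big[\Ent(Q\setminus\mathcal D)-\beta\,\E H'(\xi')
-\beta\,\E W(\xi,\xi')\Big]d\xi .
\end{equation}

\medskip\noindent\textbf{Claim 1.}
$\Ent(Q\setminus\mathcal D)\ge\frac{|Q|}{|\Lambda|}\Ent(\Lambda)
-Cm^{29}|\partial R|$.

\noindent\emph{Proof of Claim.} Every atom has entropy at most $1$, and an atom of
type 2 has entropy at most $C\eta\log m$. Hence
$\Ent(\mathcal D)\le C(m^{24}+m^{28}\log m)|\partial R|$. Now use
$\Ent(Q\setminus\mathcal D)\ge\Ent(Q)-\Ent(\mathcal D)$ and \eqref{SHEAR}.
\hfill$\blacksquare$

\medskip\noindent\textbf{Claim 2.}
$\E H'(\xi')\le\frac{|Q|}{|\Lambda|}\E H'(\omega)+Cm^{29}|\partial R|$.

\noindent\emph{Proof of Claim.} Assign half of each pair energy to each of its two
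particles. By translation invariance,
$$
\E\big[H'(\omega_Q)+\tfrac12W(\omega_Q,\omega_R)\big]
=\frac{|Q|}{|\Lambda|}\,\E H'(\omega).
$$
Lemma \ref{STAB} gives $\E n_un_v\le C$. So by \eqref{POT} and Lemma
\ref{SUMS}(i), $\E W(\omega_Q,\omega_R)\ge-C\ell^2|\partial R|$. Next, by
\eqref{POT} and \eqref{MU},
$$
H'(\xi')\le H'(\omega_Q)+\sum_{x\in\omega_{\mathcal D}}
\Big[C_0+\sum_{x'\in\omega}\psi(|x-x'|)\Big].
$$
An atom of type 1 contributes at most $C$ to the expectation of the last sum. If
$n_{u,2}$ is the occupation of an atom of type 2, then Lemma \ref{STAB} gives, for
every cell $v$,
$$
\E\,n_{u,2}n_v\le m\,\E n_{u,2}+\E[n_un_v;\,n_v>m]\le2m\eta+Ce^{-m/2}.
$$
So such an atom contributes at most $Cm\eta$. The total is at most
$C(\ell^2+m\eta\ell^3)|\partial R|\le Cm^{29}|\partial R|$.
\hfill$\blacksquare$

\medskip\noindent\textbf{Claim 3.}
$\E W(\xi,\xi')\le Cm^{29}|\partial R|$ for every $\xi\in\mathcal K_1(R)$.

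\noindent\emph{Proof of Claim.} Any particle of $\xi$ is at distance at least $1$
from any particle of $\xi'$. If their types differ, the distance is at least
$\ell$, because the one of type 2 lies neither in $\partial R$ nor in
$\partial Q$. The comparison state has constant intensities, bounded by $C$. Thus,
with $t=|x-x'|$,
$$
\E W(\xi,\xi')\le C\sum_{x\in\xi}\int_Q
\big[\ind_{\{1\le t<\ell\}}+A\ind_{\{t\ge\ell\}}\big]t^{-12}\,dx' .
$$
The first term involves only particles in $\partial R$. The regular ones
contribute at most $Cm\ell^2|\partial R|$ by Lemma \ref{SUMS}(i), and the
irregular ones at most $Cm^{26}|\partial R|$ by tameness. For the second term use
Lemma \ref{SUMS}(ii) and $\bar N_{y'}\ge m\ell^3$. It is at most
$$
CA\ell^{-9}\sum_{y\in R,\ y'\in Q}N_y|y-y'|^{-12}
\le CmA\ell^{-6}|\partial R|\le Cm^{29}|\partial R| .
\eqno\blacksquare
$$

By the three claims and \eqref{GIBBS}, the square bracket in \eqref{JEN} is at
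least $\frac{|Q|}{|\Lambda|}\log\Xi_L(\mu')-C\beta m^{29}|\partial R|$. This
proves \eqref{GOAL}.
\end{proof}

\subsection{The Weight of a Cut}

A configuration compatible with $(\Gamma,R_1,R_2)$ splits into the following
parts:
\begin{itemize}
\item $D$, the particles of type $\bi$ in $\partial R_i$, for $i=1,2$;
\item $\xi_i$, the remaining particles in $R_i$;
\item $O$, the irregular particles in $\Gamma$;
\item $\zeta_q$, the regular particles in the box $q$, for each $q\subset\Gamma$.
\end{itemize}
By (C2) and (C3), $\xi_i\in\mathcal K_i(R_i)$. Let $\chi(\zeta_q)=1$ if $q$ is
thin or mixed, and $\chi(\zeta_q)=0$ otherwise. In Appendix A (Lemmas \ref{BOX}
and \ref{SPLIT}) we show that
\begin{equation}\label{BOXB}
\int_{\mathrm{regular}}
e^{-\beta[H_\mu(\zeta_q)-\frac12r^3\chi(\zeta_q)]}\,d\zeta_q
\le e^{\beta r^3+C\beta m^{22}},
\end{equation}
where the integral is over configurations in $q$ without overfull cells, and that
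every compatible $\omega$ satisfies
\begin{equation}\label{SPLITB}
H_\mu(\omega)\ge H_\mu(\xi_1)+H_\mu(\xi_2)
+\sum_{q\subset\Gamma}\big[H_\mu(\zeta_q)-\tfrac12r^3\chi(\zeta_q)\big]
+cX(\Gamma)+cm^{30}|\Gamma| .
\end{equation}

\begin{prop}\label{PEI}
Given comparison states for both types, there is a $\tau=c(K)m^{30}$ such that
every cut satisfies
$$
\int_{\mathrm{compatible}}e^{-\beta H_\mu}d\omega
\le\exp\Big[\beta\ell^3\big(|\Gamma|+\pi_1|R_1|+\pi_2|R_2|\big)-\tau|\Gamma|\Big].
$$
\end{prop}

\begin{proof}
The parts listed above occupy disjoint sets of atoms. We may therefore insert
\eqref{SPLITB} and bound the integral by the product of the integrals over the
parts.

Proposition \ref{PASTE} applies to $\xi_1$ and $\xi_2$. By \eqref{BOXB}, the
$m^6|\Gamma|$ boxes give at most $\exp[(\beta\ell^3+C\beta m^{28})|\Gamma|]$. By
\eqref{MINO}, each block of $\partial R_i$ contributes to the integral over $D$ a
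factor of at most
$$
\sum_{n\le2m^{27}}\frac{\ell^{3n}}{n!}\le e^{m^{28}} .
$$
Each cell of $\Gamma$ contributes to the integral over $O$ a factor of at most
\begin{equation}\label{OVER}
1+\sum_{n>m}\frac{2^n}{n!}\,e^{-c\beta n^5}\le1+e^{-m}.
\end{equation}
Altogether the errors in the exponent are at most $C\beta m^{29}|\Gamma|$, against
a gain of $c\beta m^{30}|\Gamma|$. Since $m$ is large and $\beta\ge1/K$, the
result follows.
\end{proof}

\section{Proof of the Main Theorem}

We argue by contradiction. If both species were present in quantity, then both
$\pi_1$ and $\pi_2$ could be made smaller than the pressure. Summing Proposition
\ref{PEI} over cuts would then show that the pressure is smaller than itself.

\subsection{Convexity Estimates}

\begin{prop}\label{CONV}
Let $p(\mu)=1$, and suppose that $\rho_1>\eta$ and $\rho_2>\eta$ for every
$\rho\in\partial p(\mu)$. Then there is a $\Delta>0$ such that, for all large $L$,
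there are comparison states for both types with $\pi_1,\pi_2\le1-\Delta$.
Moreover $\nu_{L,\mu}(\mathcal E)\to1$.
\end{prop}

\begin{proof}
The function $g(h)=p(\mu^{i,h})+\eta h$ is convex, with $g(0)=1$. Its right
derivative at zero is $\eta-\min\{\rho_{\bi}:\rho\in\partial p(\mu)\}<0$, and
$g(h)\to\infty$ as $h\to\infty$. Let $h_0>0$ be a minimizer, and fix $h>h_0$ with
$g(h)<1$. By the convexity of $p_L$, the density of type $\bi$ under
$\nu_{L,\mu^{i,h}}$ is at most
$$
\frac{p_L(\mu^{i,h_0})-p_L(\mu^{i,h})}{h-h_0}\ \longrightarrow\
\eta-\frac{g(h)-g(h_0)}{h-h_0}\le\eta .
$$
So this is a comparison state for large $L$, and $\pi_i\to g(h)<1$. Also, by the
exponential Chebyshev inequality,
$$
\nu_{L,\mu}(N_{\bi}<\eta V)\le
e^{\beta h\eta V}\,\frac{\Xi_L(\mu^{i,h})}{\Xi_L(\mu)}
=e^{\beta V(\pi_i-p_L(\mu))}\to0 .
$$
The third condition in $\mathcal E$ is covered by Lemma \ref{STAB}.
\end{proof}

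\begin{lemma}\label{DENS}
Let $p(\mu)=1$ and $\rho\in\partial p(\mu)$. Then $\rho_1+\rho_2\ge c$. If
$\mu_i<0$, then $\rho_i\le C/|\mu_i|$.
\end{lemma}

\begin{proof}
By \eqref{MU} and Lemma \ref{STAB}(i), $H_\mu\ge-C(N_1+N_2)$. Hence
\begin{equation}\label{DILUTE}
p(\mu_1-a,\mu_2-a)\le2\beta^{-1}e^{\beta(C-a)},
\end{equation}
which is at most $\frac12$ for some $a=a(K)$. By convexity the left side is at
least $1-a(\rho_1+\rho_2)$, and the first assertion follows. For the second, say
$i=2$. Then $|\mu_2|\rho_2\le p(\mu_1,0)\le C$, again by convexity and Lemma
\ref{STAB}(i).
\end{proof}

\subsection{Proof of the Main Theorems}

\noindent\emph{Proof of Theorem \ref{RED}, item (A).} We show that some
$\rho\in\partial p(\mu)$ has $\min(\rho_1,\rho_2)\le\eta$. Suppose not, and take
$\Delta$ from Proposition \ref{CONV}. Put
$\kappa=\min(\beta\Delta\ell^3,\tau/4)$, which does not depend on $L$. By
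Proposition \ref{PEI}, for large $L$ the weight of any cut is at most
\begin{equation}\label{WEIGHT}
\exp\big[\beta V-\beta\Delta\ell^3(|\Lambda|-|\Gamma|)-\tau|\Gamma|\big]
\le e^{\beta V-\kappa|\Lambda|}\,e^{-3\tau|\Gamma|/4}.
\end{equation}

Each $R_i$ is a union of components of $\Lambda\setminus\Gamma$, so there are at
most $2^{1+26|\Gamma|}$ cuts with a given $\Gamma$. At most $C^n$ connected sets
of $n$ blocks contain a given block. Let $\sum^{(j)}$ denote the sum over cuts in
which all components of $\Gamma$ have at least $j$ blocks. Then
\begin{equation}\label{ENTR}
{\sum}^{(j)}e^{-\tau|\Gamma|/2}
\le2\exp\Big[|\Lambda|\sum_{n\ge j}\big(2^{26}Ce^{-\tau/2}\big)^n\Big]
\le2\exp\big[e^{-\tau j/4}|\Lambda|\big].
\end{equation}

Fix $J\ge2$ with $e^{-\tau J/4}\le\kappa/2$, and cover $\mathcal E$ by the cuts of
Lemma \ref{CUT}. If $j<J$, then $|\Gamma|\ge e^{-mj}|\Lambda|$. Since $\tau\ge4m$,
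it follows that
$$
e^{-\tau|\Gamma|/4}\le\exp\big[-e^{-\tau j/4}|\Lambda|\big].
$$
So by \eqref{WEIGHT} and \eqref{ENTR}, the cuts with a given $j<J$ have total
weight at most $2e^{\beta V-\kappa|\Lambda|}$. Those with $j=J$ have total weight
at most $2e^{\beta V-\kappa|\Lambda|/2}$. As $\nu_{L,\mu}(\mathcal E)\ge\frac12$
for large $L$,
$$
\Xi_L(\mu)\le2\int_{\mathcal E}e^{-\beta H_\mu}d\omega
\le4J\,e^{\beta V-\kappa|\Lambda|/2}.
$$
Letting $L\to\infty$ gives $p(\mu)\le1-\kappa/(2\beta\ell^3)$, a contradiction.
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{RED}, item (B).} For $t\in\mathbb R$, the
function $a\mapsto p(a+t,a-t)$ is convex. It tends to $0$ as $a\to-\infty$, by
stability as in \eqref{DILUTE}, and to $\infty$ as $a\to\infty$. So it equals $1$
at exactly one point $a(t)$. The function $a(\cdot)$ is concave, because
$\{p\le1\}$ is convex, and hence it is continuous. Put
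$\mu(t)=(a(t)+t,\,a(t)-t)$ and
$$
I_i=\{t:\ \rho_{\bi}\le\eta\text{ for some }\rho\in\partial p(\mu(t))\}.
$$
These sets are closed, since $\partial p$ is locally bounded and has a closed
graph. By the proof of item (A), they cover $\mathbb R$.

By \eqref{MU}, $\mu_2(t)\le C_0-2t$. So Lemma \ref{DENS} shows that $I_1$ contains
all large positive $t$. Likewise $I_2$ contains all large negative $t$. As
$\mathbb R$ is connected, there is a $t^*\in I_1\cap I_2$. Let $\mu^*=\mu(t^*)$,
and let $\rho^{(i)}$ be the point which witnesses $t^*\in I_i$. By Lemma
\ref{DENS}, $\rho^{(i)}_i\ge c-\eta\ge c/2$.
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{MAIN}.} Put $P^*=P\sigma_1^3/\varepsilon_1$
and $\vartheta=\varepsilon_2\sigma_2^{12}/(\varepsilon_1\sigma_1^{12})$. We take
as units of length and of energy
$$
\lambda=\sigma_1(4/P^*)^{1/15},\qquad
P\lambda^3=4\varepsilon_1(P^*/4)^{4/5}.
$$
In these units the pressure $P$ equals $1$, and the chemical potentials undergo
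only an affine change. With $b=(4/P^*)^{2/5}\le(4/\delta)^{2/5}$, the coefficients
of \eqref{LJ} become
\begin{align*}
a_{11}&=1,& a_{22}&=\vartheta,&
a_{12}&=\sqrt\vartheta\,s^{-6}\Big(\frac{1+s}{2}\Big)^{12},\\
b_{11}&=b,& b_{22}&=b\,\vartheta s^{-6},&
b_{12}&=b\sqrt\vartheta\,s^{-6}\Big(\frac{1+s}{2}\Big)^{6}\le b\sqrt\vartheta .
\end{align*}
The inverse temperature becomes
$\beta=4(P^*/4)^{4/5}\varepsilon_1/T\ge4(\delta/4)^{4/5}$. Thus \eqref{HK} holds
with a $K$ that depends only on $\delta$, whereas
$A\ge2^{-12}\sqrt\delta\,s^6$. For $s\ge s_0(\delta)$, Theorem \ref{RED}(B)
applies, and it bounds the stated fractions by $CA^{-2/25}\le Cs^{-12/25}$.
\qed

\section{Appendix A}

This appendix contains the energy estimates. The first of them is an elementary
form of superstability, in the sense of \cite{R70}.

\subsection{Stability}

If a cell contains $n\ge2$ particles, then
\begin{equation}\label{FIVE}
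\sum_{\{x,x'\}\text{ in the cell}}|x-x'|^{-12}\ge cn^5 .
\end{equation}
To see this, divide the cell into $k^3$ equal cubes, where
$k=\lfloor(n/2)^{1/3}\rfloor$. At least $n-k^3\ge n/2$ pairs share a cube, and
these are at distance at most $Cn^{-1/3}$.

For an overfull cell $u$ we have $n_un_v\le n_u^2$ if $v$ is not overfull, and
$n_un_v\le n_u^2+n_v^2$ in any case. So for any set $Y$ of blocks,
\begin{equation}\label{IRR}
\sum_{\substack{x,x'\text{ in }Y\\ x\text{ irregular}}}\psi(|x-x'|)
\le C\sum_{u\subset Y,\ n_u>m}n_u^2\le Cm^{-3}X(Y).
\end{equation}

\begin{lemma}\label{STAB}
Let $\mu_1,\mu_2\le C_0$, and let $\E$ refer to $\nu_{L,\mu}$.

(i) Every configuration satisfies
$$
H_\mu\ge\sum_un_u^2-C\,\#\{u:n_u>0\}
+\frac A4\sum_{\mathrm{unlike\ pairs}}|x-x'|^{-12}.
$$

(ii) $\E n_u^2\le C$, and $\nu_{L,\mu}(\sum_un_u^2>C_1V)\le e^{-\beta V}$ for some
$C_1=C_1(K)$.

(iii) $\E[n_u^2;\,n_u>m]\le Ce^{-m}$.
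\end{lemma}

\begin{proof}
The sum of $\psi$ over all pairs is at most $C\sum_un_u^2$. So (i) follows from
\eqref{POT} and \eqref{FIVE}. Since $\Xi_L\ge1$ and $\int d\omega=e^{2V}$, item
(i) gives
$$
\E\exp\Big[\beta\sum_un_u^2\Big]\le e^{C\beta V}.
$$
Item (ii) follows by the inequalities of Jensen and Chebyshev and by translation
invariance.

Let $\omega^{\rm reg}$ be the regular part of $\omega$. By \eqref{POT},
\eqref{FIVE} and \eqref{IRR},
$H_\mu(\omega)\ge H_\mu(\omega^{\rm reg})+2cX(\Lambda)$. Integrating out the
overfull cells as in \eqref{OVER}, we find
$$
\E\,e^{c\beta X(\Lambda)}\le(1+e^{-m})^V .
$$
Hence $\E X(\Lambda)\le Ce^{-m}V$, and (iii) follows by translation invariance.
\end{proof}

\subsection{A Single Box}

\begin{lemma}\label{BOX}
Let $p(\mu)=1$. If $\theta=\theta(K)$ is small enough, then \eqref{BOXB} holds.
\end{lemma}

\begin{proof}
We treat the three kinds of boxes in turn.

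\emph{Thin boxes.} There are at most $2\theta r^3$ particles, and
$H_\mu\ge-C(N_1+N_2)$. So the integral of $e^{-\beta H_\mu}$ is at most
$$
e^{C\beta\theta r^3}\sum_{n\le2\theta r^3}\frac{(2r^3)^n}{n!}
\le e^{C\beta\theta r^3}(e/\theta)^{2\theta r^3}.
$$
We fix $\theta$ so that this is at most $e^{\beta r^3/2}$ for all $\beta\ge1/K$.
The contribution to \eqref{BOXB} is then at most $e^{\beta r^3}$.

\emph{Mixed boxes.} There are at least $\theta r^3m^{21}$ unlike pairs, all at
distance at most $2r$. By Lemma \ref{STAB}(i),
$$
H_\mu\ge cAr^{-9}m^{21}-Cr^3\ge cm^{31}-Cm^{30}.
$$
Since $d\zeta_q$ has total mass $e^{2r^3}$, the contribution is at most $1$.

\emph{Pure boxes.} Let $Z_i$ be the integral of $e^{-\beta H_\mu}$ over the
regular configurations in $q$ which have only particles of type $i$. In a large
torus whose side is a multiple of $r+1$, place copies of $q$ with period $r+1$,
and fill each with such a configuration. Distinct copies are at distance at least
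$1$. By \eqref{POT} and Lemma \ref{SUMS}(i), their interaction is at most
$Cm^2r^2$ per copy. Letting the torus grow, we obtain
$$
\log Z_i\le\beta(r+1)^3p(\mu)+C\beta m^2r^2\le\beta r^3+C\beta m^{22}.
$$
An $i$--pure box has in addition at most $m^{21}$ particles of type $\bi$. As no
cell is overfull, each of them lowers $H_\mu$ by at most $Cm$. The integral over
their positions is at most $\sum_{n\le m^{21}}r^{3n}/n!\le e^{m^{22}}$. So pure
boxes contribute at most $e^{\beta r^3+C\beta m^{22}}$.
\end{proof}

\subsection{The Energy of a Cut}

\begin{lemma}\label{SPLIT}
Let $p(\mu)=1$. Every configuration compatible with $(\Gamma,R_1,R_2)$ satisfies
\eqref{SPLITB}.
\end{lemma}

\begin{proof}
Call a pair of particles \emph{broken} unless both belong to $\xi_1$, or both to
$\xi_2$, or both to the same $\zeta_q$. Then
$$
G:=H_\mu(\omega)-H_\mu(\xi_1)-H_\mu(\xi_2)-\sum_{q\subset\Gamma}H_\mu(\zeta_q)
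$$
is the energy of the broken pairs plus the chemical potential terms of $D$ and
$O$. We have $|D|\le Cm^{27}|\Gamma|$ and $|O|\le m^{-4}X(\Gamma)$. By \eqref{MU},
the chemical potential terms are at least $-C_0(|D|+|O|)$.

\medskip\noindent\textbf{Claim.} The sum of $\psi$ over the broken pairs is at
most $Cm^{28}|\Gamma|+Cm^{-3}X(\Gamma)$.

\noindent\emph{Proof of Claim.} First consider pairs whose blocks are equal or
adjacent. One of the two particles lies in $\Gamma\cup\partial R_1\cup\partial
R_2$. So both lie in the set $Y$ of blocks within distance two of $\Gamma$, and
$|Y|\le125|\Gamma|$. Every block of $Y\setminus\Gamma$ is within distance one of a
good block, and tameness gives
$$
X(Y)\le X(\Gamma)+Cm^{30}|\Gamma| .
$$
There are three cases.
\begin{itemize}
\item Pairs with an irregular particle contribute at most $Cm^{-3}X(Y)$, by
\eqref{IRR}.
\item Pairs of regular particles, one of which is in $D$, contribute at most
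$Cm|D|\le Cm^{28}|\Gamma|$.
\item In the remaining pairs, both particles are regular and they lie in different
boxes. By Lemma \ref{SUMS}(i) these contribute at most
$Cm^2r^2\cdot m^6|Y|\le Cm^{28}|\Gamma|$.
\end{itemize}

Now consider blocks $y,y'$ with $|y-y'|\ge2$. The pairs between them contribute at
most $C\ell^{-6}N_yN_{y'}|y-y'|^{-6}$. By the first inequality of \eqref{GROW},
the sum over $y,y'\in\Gamma$ is at most
$$
C\ell^{-6}\sum_{y\in\Gamma}N_y^2\le Cm^2\big[|\Gamma|+\ell^{-3}X(\Gamma)\big].
$$
If one of the two blocks lies in $R_i$ and there is a broken pair between them,
then they form a crossing pair for $R_i$. By Lemma \ref{SUMS}(ii), these
contribute at most $Cm^2|\Gamma|$.
\hfill$\blacksquare$

\medskip
We turn to the repulsive terms of \eqref{POT}. All pairs inside an overfull cell
of $\Gamma$ are broken, and by \eqref{FIVE} they give at least $cX(\Gamma)$. Let
$F'$ be the number of faulty pure boxes in $\Gamma$. Each of them touches a pure
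box of the other type. That box is also faulty, so it lies in $\Gamma$ by (C1).
The unlike pairs of regular particles between two such boxes are broken, and they
give at least
$$
\frac A4\,(\theta r^3)^2(4r)^{-12}\ge cm^{40}.
$$
Collecting terms, we have for large $m$
$$
G\ge2c'X(\Gamma)+cm^{40}F'-Cm^{28}|\Gamma|
$$
with some $c'=c'(K)>0$. The number of faulty boxes in $\Gamma$ is
$F=F'+\sum_q\chi(\zeta_q)$, and $r^3=m^{30}$. So by \eqref{SIZE},
$$
c'X(\Gamma)+cm^{40}F'+\tfrac12r^3\sum_{q\subset\Gamma}\chi(\zeta_q)
\ge c''m^{30}|\Gamma|
$$
with some $c''=c''(K)>0$. The last two displays give \eqref{SPLITB}.
\end{proof}

\section{Appendix B}

For completeness we prove two facts of a standard kind which were used above. For
the first, compare \cite{FL}. The second is the parity argument of Tim\'ar
\cite{T}.

\begin{lemma}\label{LIM}
Let $f_L(\mu)$ be the pressure in a cube of side $L$ with free boundary
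conditions. For every $\mu$, the sequences $p_L(\mu)$ and $f_L(\mu)$ converge to
the same finite limit.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\mu$, $A$ and $\beta$. The proof of Lemma
\ref{STAB}(i), and of the probability bound in (ii), applies to every $\mu$ and to
both boundary conditions. So the pressures are bounded. Also, at least half of
either partition function comes from configurations with $\sum_un_u^2\le CL^3$,
and these have at most $CL^3$ particles.

Pack cubes of integer side $t$, separated by corridors of width $\sqrt t$, into
the cube or the torus of side $L$. Fill each with at most $Ct^3$ particles. By
\eqref{POT}, the interaction between different cubes is at most
$Ct^6(\sqrt t)^{-12}=C$ per cube. Therefore
$$
\liminf_{L\to\infty}\min(p_L,f_L)\ge\frac{t^3f_t-C}{(t+\sqrt t)^3}.
$$
It follows that $f_L$ converges and that $\liminf p_L\ge\lim f_L$.

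Conversely, take a configuration on $\mathbb T_L$ with $\sum_un_u^2\le CL^3$. Open
the torus along three coordinate planes at integer positions. A pair at distance
$t$ has its shortest connecting segment severed for a fraction at most
$3(1+t)/L$ of the $L^3$ choices. So for some choice, the sum of $\psi$ over the
severed pairs is at most $CL^{-1}\sum_un_u^2\le CL^2$. In the opened cube these
pairs are at distance at least $L/2$, and their total energy is at most $C$. All
other pairs keep their distance. Hence
$\Xi_L\le2L^3e^{CL^2}e^{\beta L^3f_L}$.
\end{proof}

\begin{lemma}\label{RIM}
In the setting of Lemma \ref{CUT}, all blocks in the rim of a contour $\gamma$ of
width less than $J$ have the same type.
\end{lemma}

\begin{proof}
We work in the lift to $\mathbb Z^3$. Call an edge \emph{marked} if it joins a
block of $\gamma$ to a rim block of type 1. Suppose that a triangle of mutually
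adjacent blocks has a marked edge. Its third vertex either belongs to $\gamma$, or
is a rim block adjacent to one of type 1 and is therefore itself of type 1. In
both cases the triangle has exactly two marked edges. Every circuit is a sum of
triangles modulo two, so every circuit has an even number of marked edges.

If the rim contained blocks of both types, we could join two such blocks by a path
through $\gamma$ and by a path outside $\hat\gamma$. The resulting circuit would
have exactly one marked edge, which is impossible.
\end{proof}

\end{document}
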